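# Local convexity is not a uniform invariant, and $L_p$ is not prime for $0<p<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct non-locally convex quasi-Banach spaces that are uniformly homeomorphic to the Banach space $L_1$. The same construction gives, for $0<p<1$, a nonzero complemented subspace of $L_p$ not isomorphic to $L_p$. It also disproves Kalton's conjecture on averaging projections.

## 1. Introduction

Scalars are real, $I=(0,1)$ carries Lebesgue measure $\lambda$, and $L_r=L_r(I)$. Throughout, $0<p<1$.

### Uniform homeomorphisms

*Must a topological vector space that is uniformly homeomorphic to a Banach space be normable?* The answer is known to be positive in the following cases.

- The space is locally convex (Bessaga [7]).
- The space is locally bounded and the Banach space has roundness greater than one (Enflo [8]; see also [6, §8.7]).
- The Banach space has nontrivial type (Weston [14]).

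To my knowledge the general case has remained open, even for quasi-Banach spaces.

There are Lipschitz equivalent, non-isomorphic separable $p$-Banach spaces (Albiac and Kalton [4]), and separable Banach examples were recently announced [13]. Such examples cannot distinguish locally convex spaces from the others. Indeed, a map into a Banach space that is bi-Lipschitz for the quasi-norm gives $\|\sum x_i\|\le C\sum\|x_i\|$ by telescoping.

We answer the question negatively.

**Theorem A.** *For every $0<p<1$ there is a separable $p$-Banach space $X$ that contains an isomorphic copy of $\ell_p$ and is uniformly homeomorphic to $L_1$. In fact, $X$ with a suitable compatible translation-invariant metric is bi-Lipschitz equivalent to $L_1$. One can arrange either that $X$ contains $L_p$, or that $X^*$ separates the points of $X$.*

These spaces are not locally $r$-convex for any $r>p$. So different values of $p$ give non-isomorphic spaces, and none of them is normable.

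### Complemented subspaces and averaging

Whether $L_p$ is *prime*, that is, isomorphic to all its infinite-dimensional complemented subspaces, is a problem going back to Kalton's 1978 study of operators on $L_p$ [9]. See [11] and [12, Chapter 8] for background.

An *averaging projection* on $L_r(I;X)$ is a bounded linear map $L_r(I;X)\to X$ sending each constant function to its value. Kalton proved, under additional hypotheses on $X$, that its existence forces $X$ to be locally convex. He conjectured that, for $X\neq0$, it always forces $r\ge1$ and $X$ locally convex [10, p. 73]. Albiac, Ansorena and Berasategui [2] recall this conjecture and give counterexamples to a related statement about symmetric bases.

**Theorem B.** *For every $0<p<1$ there is a nonzero $p$-Banach space $Z_p$ with the following properties.*

1. *$Z_p$ is isomorphic to a complemented subspace of $L_p$, but not to $L_p$.*
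2. *$Z_p$ is not locally convex, and $L_r(I;Z_p)$ has an averaging projection for every $r\ge p$.*
3. *Every nonzero complemented subspace of $L_p$ is isomorphic to $L_p$ or to $Z_p$.*

Thus $L_p$ is not prime, and Kalton's conjecture fails for every exponent $r$. Theorem A and parts 1 and 2 of Theorem B are new. The fact that $L_p$ has *at most* one further type of complemented subspace is, as I recall, due to Kalton. I include a proof of it to make the classification complete.

### Method

Albiac, Ansorena and Wald [3, Proposition 3.3] construct nowhere differentiable Lipschitz curves by adding periodic blocks at geometrically separated scales. Coarse blocks are controlled by their slopes and fine blocks by their amplitudes, so one scale dominates each increment. They trace this "independence of scales" to Assouad [5].

We apply that idea to integer-valued periodic blocks with a random phase. The blocks become the digits of a binary expansion of $t\in\mathbb R$ that is Lipschitz, on average, for the metric $|t-t'|^p$ (Lemma 5). A second geometric superposition then removes the randomness. We split a function into blocks depending on finitely many variables, and each block uses the next variable as its random phase (Proposition 3).

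The other borrowed ingredients are randomized rounding, norms of approximation-space type, Pełczyński's decomposition method, and the use of Lipschitz sections to produce nonlinear equivalences, as in Aharoni and Lindenstrauss [1].

## 2. Removing randomness

A *normed group* is an abelian group $G$ with a complete, separable, translation-invariant metric. We write $|x|_G$ for the distance from $x$ to $0$. Products carry the sum metric, and $\ell_1(G)$ is the group of sequences with $\sum_j|x_j|_G<\infty$.

Write $G\approx H$ if there is a bi-Lipschitz bijection $G\to H$, not necessarily additive. Write $G\prec H$ if $H\approx G\times C$ for some normed group $C$. The relation $\prec$ is transitive.

**Lemma 1.** *If $G\prec L_1$, then $L_1\times G\approx L_1\approx L_1\times\ell_1(G)$.*

*Proof.* After a translation, a bi-Lipschitz bijection $L_1\to G\times C$ sends $0$ to $0$. Applying it coordinatewise gives
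$$L_1\approx\ell_1(L_1)\approx\ell_1(G)\times\ell_1(C).$$
Both $\ell_1(G)\times G$ and $\ell_1(G)\times\ell_1(G)$ are isometric to $\ell_1(G)$. ∎

Give $\Omega=I^{\mathbb N}$ the product measure. Let $M(G)$ be the normed group of Borel maps $f:\Omega\to G$, modulo null sets, with
$$|f|_1=\int_\Omega|f(\omega)|_G\,d\omega<\infty .$$
Let $M_n(G)$ be the closed subgroup of maps depending only on $\omega_1,\dots,\omega_n$. The union of these subgroups is dense, since it contains the simple functions built on cylinder sets.

Fix a measure-preserving Borel map $\varphi:I\to\Omega$. Put $P_0=0$ and
$$(P_nf)(\omega)=f(\omega_1,\dots,\omega_{n-1},\varphi(\omega_n)),\qquad n\ge1,$$
where the sequence $\varphi(\omega_n)$ fills the places $n,n+1,\dots$. This substitution preserves measure. Hence, for $n\geq1$, $P_n$ is an additive isometry of $M(G)$ into $M_n(G)$. Moreover,
$$P_mg=g\qquad\text{if } g\in M_n(G)\text{ and } m>n. \tag{1}$$
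By density, $P_nf\to f$ for every $f\in M(G)$. Setting $D_n=P_n-P_{n-1}$, we get
$$f=\sum_{n\ge1}D_nf,\qquad D_nf\in M_n(G). \tag{2}$$
Define
$$\mathcal Z(G)=\Big\{f\in M(G):\ |f|_{\mathcal Z}:=\sum_{n\ge1}2^n|D_nf|_1<\infty\Big\}.$$
By (2), $|f|_1\le|f|_{\mathcal Z}$. A constant function $x$ has $|x|_{\mathcal Z}=2|x|_G$.

Finally, let $\mathcal S(G)$ be the normed group of sequences $(g_n)_{n\geq1}$ with $g_n\in M_n(G)$ and norm $\sum_n2^n|g_n|_1<\infty$.

**Lemma 2.** *For $(g_n)\in\mathcal S(G)$,*
$$\Big|\sum_ng_n\Big|_{\mathcal Z}\le8\sum_n2^n|g_n|_1. \tag{3}$$
*The group $\mathcal Z(G)$ is a normed group, and $Df=(D_nf)_n$ maps it isometrically onto the range of an additive Lipschitz projection on $\mathcal S(G)$. In particular, $\mathcal Z(G)\prec\mathcal S(G)$.*

*Proof.* If $g\in M_n(G)$, then $D_mg=0$ for $m\ge n+2$ by (1), and $|D_mg|_1\le2|g|_1$ for all $m$. Thus $|g|_{\mathcal Z}\le2^{n+3}|g|_1$. The series $\sum g_n$ converges in $M(G)$ and each $D_m$ is continuous there, so (3) follows.

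Consequently $\Sigma(g_n)=\sum g_n$ defines an additive Lipschitz map $\mathcal S(G)\to\mathcal Z(G)$. The map $D$ is isometric by definition, and $\Sigma D=\mathrm{Id}$ by (2). The range of $D$ is the fixed-point set of the projection $D\Sigma$, so it is closed. Hence $\mathcal Z(G)$ is complete and separable, and $\mathcal S(G)\approx\mathcal Z(G)\times\ker\Sigma$. ∎

Let $q:B\to C$ be an additive Lipschitz map between normed groups. A *random section* of $q$ is a Borel map $s:I\times C\to B$ such that $q(s(\theta,c))=c$, $s(\theta,0)=0$, and, for some constant $\kappa$,
$$\int_0^1|s(\theta,c)-s(\theta,c')|_B\,d\theta\le\kappa\,|c-c'|_C\qquad(c,c'\in C).$$

**Proposition 3.** *If $q:B\to C$ has a random section, then*
$$\mathcal Z(B)\approx\mathcal Z(\ker q)\times\mathcal Z(C).$$

*Proof.* Applied pointwise, $q$ commutes with every $D_n$. It therefore induces an additive Lipschitz map $q:\mathcal Z(B)\to\mathcal Z(C)$ with kernel $\mathcal Z(\ker q)$.

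For $f\in\mathcal Z(C)$, put
$$(S_nf)(\omega)=s\big(\omega_{n+1},(D_nf)(\omega)\big).$$
The functions $D_nf$ and $D_nf'$ do not depend on $\omega_{n+1}$. Integrating in that variable first gives
$$|S_nf-S_nf'|_1\le\kappa\,|D_n(f-f')|_1 .$$
Also $S_n0=0$, so $S_nf\in M_{n+1}(B)$. By (3), $Sf=\sum_nS_nf$ belongs to $\mathcal Z(B)$, and
$$|Sf-Sf'|_{\mathcal Z}\le8\sum_n2^{n+1}\kappa\,|D_n(f-f')|_1=16\kappa\,|f-f'|_{\mathcal Z}.$$
Moreover, $qSf=\sum_nD_nf=f$. Thus
$$(a,f)\mapsto a+Sf\qquad\text{and}\qquad b\mapsto(b-Sqb,\ qb)$$
are mutually inverse Lipschitz maps between $\mathcal Z(\ker q)\times\mathcal Z(C)$ and $\mathcal Z(B)$. ∎

## 3. Periodic blocks and the proof of Theorem A

Let $K$ be either $\mathbb Z$ or $\mathbb Z_{\le0}$. Consider the Banach space
$$E=\Big\{x\in\mathbb R^K:\ \|x\|_E=\sum_{k\in K}2^{kp}|x_k|<\infty\Big\}$$
and its closed subgroup $\Lambda=E\cap\mathbb Z^K$. The quotient $E/\Lambda$ is a normed group under the quotient metric. Since $E$ is separable, a map into $E$ is Borel as soon as its coordinates are.

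We use the identity
$$\int_0^1\big|\lfloor u+\theta\rfloor-\lfloor v+\theta\rfloor\big|\,d\theta=|u-v|. \tag{4}$$
It holds because the floor function is monotone and $\int_0^1\lfloor u+\theta\rfloor\,d\theta=u$.

**Lemma 4.** *The quotient map $E\to E/\Lambda$ has a random section.*

*Proof.* Fix $\theta\in I$. Then $\lfloor u+\theta\rfloor=0$ when $|u|<\min(\theta,1-\theta)$, and $|\lfloor u+\theta\rfloor|\le|u|+1$ always. Hence $|\lfloor u+\theta\rfloor|\le C_\theta|u|$, and $(\lfloor x_k+\theta\rfloor)_k\in\Lambda$ for every $x\in E$. Put
$$s(\theta,x+\Lambda)=\big(x_k-\lfloor x_k+\theta\rfloor\big)_{k\in K}.$$
The $k$th coordinate is a Borel function of $\theta$ and $x_k\bmod1$, so $s$ is well defined and Borel. Its value lies in the coset $x+\Lambda$, and $s(\theta,0)=0$. By (4),
$$\int_0^1\|s(\theta,x+\Lambda)-s(\theta,y+\Lambda)\|_E\,d\theta\le2\|x-y\|_E .$$
Now take the infimum over representatives. ∎

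Let $G_p$ be the group $\mathbb R$ with $|t|_{G_p}=|t|^p$. Let $H_p$ be the group $\mathbb R$ with $|t|_{H_p}=|t|+|t|^p$.

**Lemma 5.** *The formula $q(a)=\sum_{k\in K}2^ka_k$ defines an additive Lipschitz map $\Lambda\to G_p$ when $K=\mathbb Z$, and $\Lambda\to H_p$ when $K=\mathbb Z_{\le0}$. In both cases $q$ has a random section.*

*Proof.* Since the $a_k$ are integers,
$$\Big(\sum_k2^k|a_k|\Big)^p\le\sum_k2^{kp}|a_k|^p\le\|a\|_E .$$
If $K=\mathbb Z_{\le0}$, we also have $|q(a)|\le\|a\|_E$. This proves the first assertion.

Suppose $K=\mathbb Z$. Define blocks, $2^{k+1}$-periodic in $t$, by
$$s_k(\theta,t)=\lfloor2^{-k}t+\theta\rfloor-2\lfloor2^{-k-1}t+\theta\rfloor .$$
In terms of fractional parts,
$$s_k(\theta,t)=-\theta-\{2^{-k}t+\theta\}+2\{2^{-k-1}t+\theta\}\in(-2,2),$$
so $s_k(\theta,t)\in\{-1,0,1\}$. For fixed $(\theta,t)$ it vanishes for all large $k$. Hence $s=(s_k)_k$ is a Borel map into $\Lambda$, and $s(\theta,0)=0$.

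Put $\rho_k=2^k\lfloor2^{-k}t+\theta\rfloor$, so that $2^ks_k=\rho_k-\rho_{k+1}$. We have $\rho_k=0$ for large $k$, and $\rho_k\to t$ as $k\to-\infty$. Therefore $q(s(\theta,t))=t$.

Let $h=|t-t'|>0$. The bound $|s_k|\leq1$ and (4) give
$$\int_0^1|s_k(\theta,t)-s_k(\theta,t')|\,d\theta\le2\min(1,2^{-k}h).$$
Splitting the scales at $h$, we obtain
$$\int_0^1\|s(\theta,t)-s(\theta,t')\|_E\,d\theta\le2\sum_{2^k\le h}2^{kp}+2h\sum_{2^k>h}2^{k(p-1)}\le C_ph^p,$$
where $C_p=2(1-2^{-p})^{-1}+2(1-2^{p-1})^{-1}$. The second series converges because $p<1$.

If $K=\mathbb Z_{\le0}$, keep $s_k$ for $k<0$ and set $s_0(\theta,t)=\lfloor t+\theta\rfloor=\rho_0$. The sum again telescopes to $t$. By (4), the last integral is now at most $h+C_ph^p$. ∎

Define
$$Z_p=\mathcal Z(G_p),\qquad Y_p=\ell_1(\mathcal Z(H_p)).$$
Explicitly, $Z_p$ is the $p$-Banach space of all $f\in L_p(\Omega)$ with
$$\|f\|_{Z_p}^p=\sum_{n\ge1}2^n\|P_nf-P_{n-1}f\|_p^p<\infty .$$

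**Proof of Theorem A.** The space $\mathcal S(E)$ is the $L_1$-space of an atomless $\sigma$-finite measure on the standard Borel space $\bigsqcup_n(I^n\times K)$. It is therefore isometric to $L_1$. For either choice of $K$, Lemma 4, Proposition 3 and Lemma 2 give
$$\mathcal Z(\Lambda)\prec\mathcal Z(E)\prec L_1 .$$
By Lemma 5 and Proposition 3, $\mathcal Z(G_p)\prec L_1$ and $\mathcal Z(H_p)\prec L_1$. Lemma 1 now yields
$$L_1\times Z_p\ \approx\ L_1\ \approx\ L_1\times Y_p. \tag{5}$$

On $L_1\times Z_p$ the group norm is $\|u\|_1+\|z\|_{Z_p}^p$. It has the same neighbourhoods of zero as the $p$-norm $(\|u\|_1^p+\|z\|_{Z_p}^p)^{1/p}$, and hence defines the same uniform structure. So the $p$-Banach space $L_1\oplus Z_p$ is uniformly homeomorphic to $L_1$. For functions $g$ of $\omega_1$ alone, (3) gives
$$\|g\|_p^p\le\|g\|_{Z_p}^p\le16\|g\|_p^p. \tag{6}$$
Thus this space contains $L_p$, and therefore $\ell_p$.

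For $y=(y_j)\in Y_p$ and $r\in\{p,1\}$, put
$$N_r(y)=\sum_{j,n}2^n\int_\Omega|D_ny_j|^r .$$
The group norm of $Y_p$ is $N_1+N_p$. It has the same neighbourhoods of zero as the $p$-norm $(N_1^p+N_p)^{1/p}$. By (5), the $p$-Banach space $L_1\oplus Y_p$ is uniformly homeomorphic to $L_1$. Its dual separates points, because $\|u\|_1+N_1(y)$ is a continuous norm on it. For a sequence of constant functions $y_j=t_j$ we have $N_r(y)=2\sum_j|t_j|^r$, so these sequences form a copy of $\ell_p$. ∎

## 4. Proof of Theorem B, parts 1 and 2

**Proposition 6.** *Let $X$ be a separable $p$-Banach space, viewed as a normed group with $|x|_X=\|x\|^p$. Then $\mathcal Z(X)$, with the $p$-norm $|\cdot|_{\mathcal Z}^{1/p}$, is a $p$-Banach space containing $X$. For every $r\ge p$, the space $L_r(I;\mathcal Z(X))$ has an averaging projection.*

*Proof.* The constant functions give the copy of $X$. The inclusion $L_r(I;\mathcal Z(X))\subset L_p(I;\mathcal Z(X))$ is contractive, so it suffices to treat $r=p$.

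Let $F\in L_p(I;\mathcal Z(X))$. The map $\theta\mapsto D_n(F(\theta))$ belongs to $L_p(I;L_p(I^n;X))$. Taking $\theta$ as the variable $\omega_{n+1}$ identifies this map with an element $A_nF$ of $M_{n+1}(X)$, and
$$|A_nF|_1=\int_0^1|D_n(F(\theta))|_1\,d\theta .$$
By (3), the linear map $AF=\sum_nA_nF$ satisfies
$$|AF|_{\mathcal Z}\le16\int_0^1|F(\theta)|_{\mathcal Z}\,d\theta .$$
If $F$ is constantly equal to $f$, then $A_nF=D_nf$, so $AF=f$. ∎

Taking $X=\mathbb R$ and using (6) proves part 2.

The space $\mathcal S(G_p)$ is linearly isometric to $L_p$, and the projection in Lemma 2 is linear in this case. So $Z_p$ is isomorphic to a complemented subspace of $L_p$. Part 1 now follows from part 2 and the next lemma, which is a known consequence of Kalton's theory [9]. Here is a direct proof.

**Lemma 7.** *There is no averaging projection on $L_p(I;L_p)$.*

*Proof.* Let $\mathcal D_n$ be the partition of $I$ into dyadic intervals of length $2^{-n}$, and let $Q_n(s)$ be the one containing $s$. For an operator $T$ on $L_p$, put
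$$\Delta_nT=\sum_{Q\in\mathcal D_n}1_Q\cdot T1_Q,\qquad V_n=\sum_{Q\in\mathcal D_n}|T1_Q|^p .$$
The sequence $V_n$ increases and $\int V_n\le\|T\|^p$. Hence $\sup_nV_n<\infty$ almost everywhere.

For almost every $s$,
$$\Delta_{k-1}T(s)-\Delta_kT(s)=\big(T1_{Q_{k-1}(s)\setminus Q_k(s)}\big)(s).$$
For $1\le k\le n$, the sets $Q_{k-1}(s)\setminus Q_k(s)$ are pairwise disjoint, and each is a union of members of $\mathcal D_n$. Therefore
$$\sum_{k=1}^n|\Delta_{k-1}T(s)-\Delta_kT(s)|^p\le V_n(s).$$
It follows that $\Delta T=\lim_n\Delta_nT$ exists almost everywhere. It is linear in $T$, and $\Delta\,\mathrm{Id}=1$.

If $Q\in\mathcal D_m$ and $n\ge m$, then $\int_Q|\Delta_nT|^p\le\|T\|^p\lambda(Q)$. Fatou's lemma and Lebesgue differentiation give $|\Delta T|\le\|T\|$ almost everywhere.

Suppose $A$ is an averaging projection. Partition $I$ into sets $B_1,\dots,B_m$ of equal measure. Let $T_jf$ be the image under $A$ of the function $\theta\mapsto1_{B_j}(\theta)f$. Then $\sum_jT_j=\mathrm{Id}$ and $\|T_j\|\le\|A\|m^{-1/p}$. So
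$$1=\sum_j\Delta T_j\le\|A\|\,m^{1-1/p},$$
which fails for large $m$. ∎

## 5. Proof of Theorem B, part 3

This section is not used in the preceding proofs. It relies on the following published result.

**Kalton's representation theorem** ([9]; see also [12, Chapter 8]). *Every operator $T$ on $L_p$ has the form*
$$Tf(s)=\sum_{n\ge1}a_n(s)f(\sigma_n(s))\quad\text{a.e.},$$
*where $a_n:I\to\mathbb R$ and $\sigma_n:I\to I$ are Borel, $\sigma_m(s)\ne\sigma_n(s)$ for $m\ne n$, and the measures $\nu_n=|a_n|^p\lambda$ satisfy $\sum_n(\sigma_n)_*\nu_n\le\|T\|^p\lambda$.*

We also need two standard facts. Let $\nu$ be a finite Borel measure on $I$, let $\sigma:I\to I$ be Borel, and put $\mu=\sigma_*\nu$.

- **(D1)** There is a Borel map $\psi:I^2\to I$ with $\psi_*(\mu\otimes\lambda)=\nu$ and $\sigma(\psi(t,\theta))=t$ for $\mu\otimes\lambda$-almost every $(t,\theta)$.
- **(D2)** Either $\sigma$ is injective on a Borel set of positive $\nu$-measure, or there is a Borel function $u$ with $(\sigma,u)_*\nu=\mu\otimes\lambda$.

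To see these, disintegrate $\nu=\int\nu^t\,d\mu(t)$ along $\sigma$. For (D1), let $\psi(t,\cdot)$ be the quantile function of $\nu^t$. For (D2), if almost every $\nu^t$ is atomless, take $u(s)=\nu^{\sigma(s)}((0,s])$. Otherwise, for some rational interval $Q$, the set
$$\{s\in Q:\ \nu^{\sigma(s)}(\{s\})>\tfrac12\nu^{\sigma(s)}(Q)\}$$
has positive measure, and $\sigma$ is injective on it.

An operator $S$ *factors through* $T$ if $S=UTV$ for some operators $U,V$. Let $J_\mu:L_p(\mu)\to L_p(\mu\otimes\lambda)$ add a dummy variable, $J_\mu f(t,\theta)=f(t)$, and put $J=J_\lambda$. If $\mu$ is a nonzero atomless $\sigma$-finite measure on a standard Borel space, then $J_\mu$ equals $J$ up to surjective isometries.

**Lemma 8.** *Let $T\ne0$ be an operator on $L_p$.*

*(a) $J$ factors through $T$.*

*(b) Either $\mathrm{Id}_{L_p}$ factors through $T$, or $T$ factors through $J$.*

*Proof.* Represent $T$ as above. Take any $n$ and any Borel set $B_0\subset\{a_n\ne0\}$ of positive measure. We first localize $T$ so that its $n$th term dominates.

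Let $h$ be the density of $(\sigma_n)_*(\nu_n|_{B_0})$. It is bounded and nonzero. For $m\ne n$, let $C_{m,k}$ be the set of $s$ for which $\sigma_m(s)$ and $\sigma_n(s)$ lie in the same member of $\mathcal D_k$. Let $h_k$ be the density of $\sum_{m\ne n}(\sigma_m)_*(\nu_m|_{C_{m,k}})$.

As $k\to\infty$ we have $C_{m,k}\downarrow\emptyset$. Since $\sum_m\nu_m(I)<\infty$, it follows that $\int h_k\to0$. So there are $c>0$, an integer $k$, and a Borel set $A$ of positive measure inside one member of $\mathcal D_k$, such that $h\ge c$ and $h_k\le c/2$ on $A$.

Put $B=B_0\cap\sigma_n^{-1}(A)$, $\nu=\nu_n|_B$ and $\mu=(\sigma_n)_*\nu=h1_A\lambda$. Extend functions in $L_p(\mu)$ by zero outside $A$. Define $T',R:L_p(\mu)\to L_p(\nu)$ by
$$T'f=(Tf/a_n)|_B=f\circ\sigma_n+Rf .$$
Then $T'$ factors through $T$. If $s\in B$, $m\neq n$ and $f(\sigma_m(s))\ne0$, then $s\in C_{m,k}$. Hence
$$\|Rf\|^p\le\int_A|f|^ph_k\,d\lambda\le\tfrac12\|f\|_{L_p(\mu)}^p. \tag{7}$$

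(a) Apply (D1) to $\nu$ and $\sigma_n$, and put $Ug=g\circ\psi$. Then $U:L_p(\nu)\to L_p(\mu\otimes\lambda)$ is an isometry, and $UT'=J_\mu+UR$. Consider three operators from $L_p(\mu\otimes\lambda)$ to $L_p(\mu\otimes\lambda\otimes\lambda)$:

- $J'$ adds a last dummy variable $\theta'$.
- $V$ is the surjective isometry induced by a measure isomorphism $I^2\to I$ in the last two variables.
- $R'$ is given by $(R'F)(\cdot,\cdot,\theta')=UR(F(\cdot,\theta'))$.

We have $VJ_\mu=J'J_\mu$ and $R'J_\mu=J'UR$. Therefore
$$J'UT'=(V+R')J_\mu .$$
By (7), $\|R'\|^p\le1/2$, so $V+R'$ is invertible by the Neumann series. Thus $J_\mu$, and hence $J$, factors through $T$.

(b) Suppose some $\sigma_n$ is injective on a Borel set of positive $\nu_n$-measure. Choose $B_0$ inside that set. Then $f\mapsto f\circ\sigma_n$ is an isometry of $L_p(\mu)$ onto $L_p(\nu)$. By (7), $T'$ is invertible, so $\mathrm{Id}_{L_p}$ factors through $T$.

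Otherwise, (D2) gives for each $n$ a function $u_n$ with $(\sigma_n,u_n)_*\nu_n=((\sigma_n)_*\nu_n)\otimes\lambda$. Put
$$\widetilde TF(s)=\sum_na_n(s)F(\sigma_n(s),u_n(s)).$$
Since $\sum_n\int|F(\sigma_n,u_n)|^p\,d\nu_n\le\|T\|^p\|F\|_p^p$, this defines an operator $L_p(I^2)\to L_p$. Clearly $T=\widetilde TJ$. ∎

**Proof of part 3.** Put $X=\ell_p(Z_p)$. We need two factorizations.

First, $J$ factors through the space $Z_p$. Indeed, up to a measure isomorphism, $J$ is the composition of the bounded inclusions $M_1(G_p)\subset Z_p\subset M(G_p)$.

Second, $\mathrm{Id}_X$ factors through $J$. To see this, map $f\in Z_p$ to $(D_nf)_n\in\mathcal S(G_p)$, regard each $D_nf$ as an element of $M_{n+1}(G_p)$, and sum. The composition is the identity of $Z_p$. The last step is bounded by (3), and the middle step has the form $J_\mu$. An $\ell_p$-sum of countably many copies of $J_\mu$ again has this form, which proves the claim.

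We use Pełczyński's decomposition method: if two quasi-Banach spaces embed complementably in each other and one is isomorphic to its own $\ell_p$-sum, then they are isomorphic.

Let $W$ be the range of a nonzero projection $P$ on $L_p$. If $\mathrm{Id}_{L_p}$ factors through $P$, then $L_p$ embeds complementably in $W$, so $W\cong L_p$.

Otherwise $P$ factors through $J$ by Lemma 8(b). The first factorization shows that $W$ embeds complementably in $Z_p$, and hence in $X$. The second factorization and Lemma 8(a) show that $X$ embeds complementably in $W$. So $W\cong X$.

By part 1, $Z_p$ itself falls in the second case. Hence $X\cong Z_p$. ∎

**Remark.** Theorem A does not decide whether $L_p$ itself is uniformly homeomorphic to $L_1$. The mechanism of Proposition 3 also produces an averaging projection, so by Lemma 7 it does not apply directly to $L_p$.

## References

1. I. Aharoni and J. Lindenstrauss, *Uniform equivalence between Banach spaces*, Bull. Amer. Math. Soc. 84 (1978).
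2. F. Albiac, J. L. Ansorena and M. Berasategui, *Boundedness of the averaging projections in nonlocally convex Lorentz sequence spaces and applications to basis theory*, arXiv:2605.11295.
3. F. Albiac, J. L. Ansorena and P. Wald, *Differentiability of Lipschitz curves in $p$-Banach spaces*, arXiv:2609.26992.
4. F. Albiac and N. J. Kalton, *Lipschitz structure of quasi-Banach spaces*, Israel J. Math. 170 (2009).
5. P. Assouad, *Plongements lipschitziens dans $\mathbf R^n$*, Bull. Soc. Math. France 111 (1983).
6. F. P. Baudier and G. Lancien, *Asymptotic and nonlinear geometries of Banach spaces and their interactions*, arXiv:2512.00817.
7. C. Bessaga, *On topological classification of complete linear metric spaces*, Fund. Math. 56 (1965).
8. P. Enflo, *Uniform structures and square roots in topological groups I, II*, Israel J. Math. 8 (1970).
9. N. J. Kalton, *The endomorphisms of $L_p$ $(0\le p\le1)$*, Indiana Univ. Math. J. 27 (1978).
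10. N. J. Kalton, *Compact and strictly singular operators on certain function spaces*, Arch. Math. 43 (1984).
11. N. J. Kalton, *Quasi-Banach spaces*, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.
12. N. J. Kalton, N. T. Peck and J. W. Roberts, *An F-space Sampler*, Cambridge University Press, 1984.
13. OpenAI, *Lipschitz equivalent separable Banach spaces need not be linearly isomorphic*, preprint, September 2026, github.com/openai/math.
14. A. Weston, *Linearization of certain uniform homeomorphisms*, J. Aust. Math. Soc. 82 (2007).
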